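\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ric}{Ric}
\DeclareMathOperator{\hess}{Hess}
\DeclareMathOperator{\vol}{vol}

\title[Horizons with zero cosmological constant]{Toric rigidity of five-dimensional extreme horizons and its failure: The case of zero cosmological constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every rotating vacuum near horizon geometry with closed cross-sections has a rotational Killing field. In five spacetime dimensions with zero cosmological constant, those with two commuting rotational Killing fields have been classified. We show that this classification does not cover all solutions: there are Ricci-flat near horizon geometries whose cross-section is a $3$-sphere with exactly one Killing field. They are found by degree theory on a teardrop orbifold, using the electric-magnetic duality of the reduced equations. For horizons on the $3$-sphere whose canonical Killing field generates a circle action without fixed points, we also prove a sharp volume inequality, with equality exactly when a second Killing field exists. Equality always holds if both weights of the action are large.
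\end{abstract}

\maketitle

\section{Introduction}

\noindent A basic problem in the theory of extreme black holes is to list the possible geometries of their horizons. In vacuum, a closed cross-section $M$ of a degenerate Killing horizon carries a Riemannian metric $g$ and a $1$-form $X$ obeying the $m=2$ case of the quasi-Einstein equation
\begin{equation}\label{eq1.1}
\ric+\frac12\pounds_Xg-\frac1mX\otimes X=\lambda g .
\end{equation}
Here $\lambda$ is the cosmological constant, and we identify $1$-forms with vector fields using $g$. This paper concerns the case $\lambda=0$,
\begin{equation}\label{eq1.2}
\ric+\frac12\pounds_Xg-\frac12X\otimes X=0 .
\end{equation}
Each solution of \eqref{eq1.2} determines a Ricci-flat spacetime, its \emph{near horizon geometry} \cite{KL13}, with metric
\[
\tfrac12r^2\left(|X|^2-\dv X\right)dv^2+2\,dv\,dr+2r\,X\,dv+g .
\]

Two special cases are well understood. If $X$ is closed then $X=0$ \cite{CRT,BGKW1}. If $X$ is divergence-free then it is a Killing field of constant length, by a theorem of Bahuaud, Gunasekaran, Kunduri, and Woolgar \cite{BGKW2}, and when $\dim M=3$ the metric is then locally homogeneous \cite{Cochran}. The general case was treated by Dunajski and Lucietti \cite{DL} (see \cite{CD} for other values of $m$). They proved that if $X\not\equiv0$ solves \eqref{eq1.2} on a closed manifold, there is a unique function $\Gamma>0$ such that
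\begin{equation}\label{eq1.3}
K:=\Gamma X+d\Gamma\ \text{ is a nonzero Killing field},\qquad K(\Gamma)=0,\qquad \frac12\Delta\Gamma-\frac{|K|^2}{2\Gamma}=-1 .
\end{equation}
When $\dim M=2$, it follows that the horizon is that of the extreme Kerr black hole.

Now let $\dim M=3$. Call a solution \emph{toric} if it is preserved by an effective action of a $2$-torus. Kunduri and Lucietti \cite{KL09} classified the toric solutions of \eqref{eq1.2} (see also \cite{HI}). The nontrivial ones are locally the horizons of extreme Myers-Perry black holes, Kaluza-Klein black holes, and Kerr strings. So the classification in five spacetime dimensions would be complete if the Killing field \eqref{eq1.3} were always accompanied by a second one. Horizons with a single rotational symmetry are known in higher dimensions \cite{KL10,KL12}. In five dimensions, Colling and Liu \cite{CL} obtain a second Killing field for a class of charged horizons, and remark that all the known rotating solutions are toric.

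Our main theorem shows that the second Killing field need not exist. We say that a vector field on ${\mathbb S}^3\subset{\mathbb C}^2$ has \emph{weights} $(p,q)$, for coprime positive integers $p,q$, if up to a diffeomorphism and a constant factor it generates the action $(z_1,z_2)\mapsto(e^{ipt}z_1,e^{iqt}z_2)$.

\begin{theorem}\label{theorem1.1}
For each integer $q$ with $2\le q\le9$ there is a smooth solution $(g,X)$ of \eqref{eq1.2} on ${\mathbb S}^3$ such that $K$ has weights $(1,q)$ and every Killing field of $g$ is a constant multiple of $K$.
\end{theorem}

\begin{remark}\label{remark1.2}
The cosmological constant in Theorem \ref{theorem1.1} is exactly zero. We do not obtain the solutions by perturbing known ones, and we have no closed formula for them. We do not know whether they occur as horizons of asymptotically flat black holes.
\end{remark}

Hollands and Ishibashi \cite{HI} classified the Ricci-flat near horizon geometries in $D$ spacetime dimensions that have $D-3$ commuting rotational symmetries. That hypothesis is not automatic on the topologies in their list.

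\begin{corollary}\label{corollary1.3}
Equation \eqref{eq1.2} has solutions with exactly one Killing field, up to scale, on infinitely many lens spaces. For every $D\ge5$ it has solutions on ${\mathbb S}^3\times T^{D-5}$ whose isometry group has dimension $D-4$.
\end{corollary}

Some rigidity does survive. If the flow of $K$ is not periodic, its closure is a torus and the solution is toric. If it is periodic and $K$ has no zero on ${\mathbb S}^3$, then $K$ has weights $(p,q)$ for some $p,q$, and we have the following.

\begin{theorem}\label{theorem1.4}
Let $(g,X)$ solve \eqref{eq1.2} on ${\mathbb S}^3$, and suppose that $K$ has weights $(p,q)$. Let $\ell(x)$ be the length of the orbit of $K$ through $x$.
\begin{itemize}
\item[i)] For every $x$,
\begin{equation}\label{eq1.4}
\vol({\mathbb S}^3,g)\le4\pi\,\Gamma(x)\,\ell(x).
\end{equation}
Equality holds for some $x$ if and only if the solution is toric.
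\item[ii)] There is a universal constant $p_0$ such that the solution is toric whenever $p,q\ge p_0$.
\end{itemize}
\end{theorem}

We have not determined $p_0$, and we do not treat the case in which $K$ has zeroes.

Both theorems are proved on the orbit space of $K$. This is an orbifold $2$-sphere $\Sigma_{p,q}$ with cone points of orders $p$ and $q$. Kaluza-Klein reduction turns \eqref{eq1.2} into the case $\gamma=\sqrt3$ of the following system for a metric $h$, with scalar curvature $R_h$, and functions $u>0$ and $\phi$:
\begin{align}
\tfrac12R_h&=u^{-1}\Delta u+|\nabla\phi|^2+u^{-4}\cosh2\gamma\phi,\label{eq1.5}\\
\tfrac12\Delta(u^2)&=u^{-2}\cosh2\gamma\phi-1,\label{eq1.6}\\
\dv(u^2\nabla\phi)&=-\gamma u^{-2}\sinh2\gamma\phi.\label{eq1.7}
\end{align}
The system is invariant under $\phi\mapsto-\phi$. This is the familiar electric-magnetic duality of Kaluza-Klein theory \cite{GW}, and it has no evident counterpart in \eqref{eq1.2}. Take a conformal coordinate $w=\tau+i\theta$, with $\theta\in{\mathbb R}/2\pi{\mathbb Z}$, in which the cone points of orders $p$ and $q$ lie at $\tau=-\infty$ and $\tau=+\infty$. Call $(h,u,\phi)$ \emph{symmetric} if $h$ and $u$ are invariant, and $\phi$ changes sign, under each of the maps $\theta\mapsto-\theta$ and $\theta\mapsto\theta+\pi$.

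\begin{proposition}\label{proposition1.5}
For $\gamma=\sqrt3$ and $2\le q\le9$, the system \eqref{eq1.5}--\eqref{eq1.7} has a smooth symmetric solution on $\Sigma_{1,q}$ with $\phi\not\equiv0$.
\end{proposition}

The idea is to vary $\gamma$. We show that symmetric solutions form a compact set, modulo translation in $\tau$, as $\gamma$ runs from $0$ to $\sqrt3$. At $\gamma=0$ there is just one. It has $\phi=0$, so it solves the equations for every $\gamma$, but its Leray-Schauder index at $\gamma=\sqrt3$ is opposite to its index at $\gamma=0$. Hence another solution must exist. The blow-up analysis is in the spirit of Brezis and Merle \cite{BM}, and the use of a symmetry to prevent concentration goes back to Moser \cite{Moser}. We fix the gauge by a multiplier which vanishes because of an identity of Kazdan-Warner type \cite{KW}.

Subsections \ref{subsection2.1} and \ref{subsection2.2} contain the reduction and the local estimates. Compactness is proved in subsection \ref{subsection2.3}, and the results above are deduced in subsection \ref{subsection2.4}. Appendix \ref{appendix} treats the explicit solution with $\phi=0$. Smoothness on $\Sigma_{p,q}$ always means smoothness in the uniformizing coordinates $e^{w/p}$ and $e^{-w/q}$.

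\section{The proofs of the results}

\subsection{Preliminaries}\label{subsection2.1}

\begin{lemma}\label{lemma2.1}
If $(g,X)$ solves \eqref{eq1.2} on a closed manifold and $X\not\equiv0$, then every Killing field $Z$ of $g$ preserves $X$, $\Gamma$, and $K$.
\end{lemma}

\begin{proof}
Let $Y=\pounds_ZX$. Differentiating \eqref{eq1.2} along $Z$ gives $(\nabla_VY)(V)=X(V)Y(V)$ for every vector $V$. So along a geodesic $c$, the bounded function $y=\Gamma Y(\dot c)$ obeys $\dot y=\Gamma^{-1}\langle K,\dot c\rangle y$. The quantity $\langle K,\dot c\rangle$ is constant. If it is nonzero then $y$ is unbounded unless it vanishes. Thus $Y$ annihilates a dense set of tangent vectors, so $Y=0$. Since $\Gamma$ is unique, $Z$ also preserves $\Gamma$ and $K$.
\end{proof}

We next write \eqref{eq1.5}--\eqref{eq1.7} in a conformal coordinate $z$. Put $u=e^U$ and $u^2h=e^{2\omega}|dz|^2$, and define the densities
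\begin{equation}\label{eq2.1}
\begin{gathered}
E_\pm=\tfrac12e^{2\omega-6U\pm2\gamma\phi},\qquad E=E_++E_-,\qquad B=e^{2\omega-4U},\\
\mu=|\nabla U|^2+|\nabla\phi|^2+E,\qquad e=\mu+B .
\end{gathered}
\end{equation}
Derivatives here are Euclidean. The system is the case $\kappa=0$ of
\begin{equation}\label{eq2.2}
\begin{split}
\Delta\omega&=-\mu,\\
\Delta U&=E-(1+\kappa\chi)B-2|\nabla U|^2,\\
\Delta\phi&=-\gamma(E_+-E_-)-2\nabla U\cdot\nabla\phi .
\end{split}
\end{equation}
Here $\kappa$ is a constant and $\chi=\tanh\tau$, which is smooth on $\Sigma_{p,q}$. The extra term will be used to fix the gauge.

\begin{lemma}\label{lemma2.2}
Every solution of \eqref{eq2.2} on $\Sigma_{p,q}$ has $\kappa=0$ and obeys
\begin{equation}\label{eq2.3}
Q:=U_{ww}+3U_w^2-2\omega_wU_w+\phi_w^2=0 .
\end{equation}
That is, $\hess u+u\,d\phi\otimes d\phi$ is a multiple of $h$. Moreover,
\begin{equation}\label{eq2.4}
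\int\mu=2\pi\left(\frac1p+\frac1q\right),\qquad\int B\le\int\mu .
\end{equation}
\end{lemma}

\begin{proof}
Differentiate $Q$ with respect to $\bar w$. Eliminate the mixed second derivatives by \eqref{eq2.2}, and use
\[
E_w=(2\omega_w-6U_w)E+2\gamma\phi_w(E_+-E_-),\qquad B_w=(2\omega_w-4U_w)B .
\]
The terms containing $E_\pm$ cancel, and we are left with $Q_{\bar w}+2U_{\bar w}Q=-\frac14\kappa\chi_wB$. Equivalently,
\begin{equation}\label{eq2.5}
\partial_{\bar w}(u^2Q)=-\tfrac14\kappa\chi_wu^2B .
\end{equation}
Now $Q\,dw^2$ is the $(2,0)$ part of the smooth tensor $u^{-1}\hess u+d\phi\otimes d\phi$, so $Q\to0$ as $\tau\to\pm\infty$. Integrating \eqref{eq2.5} over the cylinder and using $\chi_w>0$, we get $\kappa=0$. Then $u^2Q$ is holomorphic and tends to zero at both ends, so it vanishes.

The first part of \eqref{eq2.4} is the Gauss-Bonnet formula for $u^2h$. The second follows by integrating the equation for $U$.
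\end{proof}

We call the integral of $\mu$ over a set the \emph{mass} of that set.

\begin{lemma}\label{lemma2.3}
Let $\gamma=\sqrt3$. Up to homothety, the solutions of \eqref{eq1.2} on ${\mathbb S}^3$ for which $K$ has weights $(p,q)$ correspond to the solutions of \eqref{eq1.5}--\eqref{eq1.7} on $\Sigma_{p,q}$, by
\begin{equation}\label{eq2.6}
\begin{gathered}
g=f^{-1}h+f^2\eta^2,\qquad f=e^{2\phi/\sqrt3},\qquad\Gamma=u^2/f,\\
K=\sqrt2\,\xi,\qquad d\eta=\sqrt2\,u^{-2}f^{-3}dA_h .
\end{gathered}
\end{equation}
Here $\xi$ generates the circle action and $\eta$ is a connection form with $\eta(\xi)=1$.
\end{lemma}

\begin{proof}
Let $v=\sqrt\Gamma$ and $X=(\sqrt2\,\xi-d\Gamma)/\Gamma$, where $\xi$ is Killing and $\xi(\Gamma)=0$. Then \eqref{eq1.2} reads
\[
\ric=2v^{-1}\hess v+v^{-4}\xi\otimes\xi .
\]
Write $g=k+f^2\eta^2$ and $d\eta=\beta\,dA_k$, where $k$ is the quotient metric. The mixed, vertical, and horizontal components of this equation are, with all derivatives taken with respect to $k$,
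\begin{align*}
d(v^2f^3\beta)&=0,\\
-f^{-1}\Delta f+\tfrac12f^2\beta^2&=2(vf)^{-1}\langle\nabla v,\nabla f\rangle+v^{-4}f^2,\\
\tfrac12\left(R_k-f^2\beta^2\right)k&=f^{-1}\hess f+2v^{-1}\hess v .
\end{align*}
The constant $v^2f^3\beta$ is nonzero because the Euler number of the fibration is nonzero. The homothety $(g,\Gamma)\mapsto(c^2g,c^2\Gamma)$ preserves \eqref{eq1.3} and multiplies this constant by $c^3$. So, after choosing the orientation, we may take it to be $\sqrt2$.

Now set $h=fk$ and $u^2=v^2f$. The vertical equation becomes
\[
\dv_h(u^2\nabla\log f)=-u^{-2}(f^3-f^{-3}),
\]
which is \eqref{eq1.7}. Given this, the horizontal equation becomes
\[
\left(\tfrac12R_h-u^{-4}\cosh2\sqrt3\phi\right)h=2\left(u^{-1}\hess_hu+d\phi\otimes d\phi\right).
\]
Its trace is \eqref{eq1.5} and its trace-free part is \eqref{eq2.3}. Since $\Delta_g\Gamma=\dv_h(u^2\nabla\log\Gamma)$, the last equation in \eqref{eq1.3} becomes \eqref{eq1.6}.

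Conversely, take a solution of \eqref{eq1.5}--\eqref{eq1.7}. It obeys \eqref{eq2.3} by Lemma \ref{lemma2.2}. Consider the linear action on ${\mathbb S}^3$ with weights $(p,q)$. Scale its generator $\xi$ so that the curvature of a connection has the same integral over $\Sigma_{p,q}$ as $\sqrt2\,u^{-2}f^{-3}dA_h$. The two forms then differ by an exact form, so some connection $\eta$ obeys \eqref{eq2.6}. The resulting $g$ and $X$ are smooth on ${\mathbb S}^3$, and the computation above shows that they solve \eqref{eq1.2}.
\end{proof}

\subsection{Local estimates}\label{subsection2.2}

In this subsection we consider sequences of solutions of \eqref{eq2.2} on plane domains, with $\kappa=0$, with $\gamma_j\in[0,\sqrt3]$, and with $\int e_j$ bounded. We pass to subsequences without comment.

Suppose that $e_j$ is locally uniformly bounded on a connected domain. Then $U_j$ and $\phi_j$ have locally bounded gradients and Laplacians. After subtracting constants, they converge in $C^1_{\rm loc}$. Each of $\log E_{+,j}$, $\log E_{-,j}$, and $\log B_j$ is locally bounded above and has locally bounded Laplacian. By the Harnack inequality, each either tends to $-\infty$ locally uniformly or converges in $C^1_{\rm loc}$.

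We thus obtain a \emph{limit} $(U,\phi,E_\pm,B)$ in which each of $E_+$, $E_-$, $B$ is either positive or identically zero, and $e_j\to e$ locally uniformly. The limit obeys the last two equations of \eqref{eq2.2} weakly. If $E_\pm>0$, then $\log E_\pm=2\omega-6U\pm2\gamma\phi$ for some $\omega$ with $\Delta\omega=-\mu$. The equation for $U$ also shows that
\begin{equation}\label{eq2.7}
\text{if a limit has }\mu\equiv0,\text{ then it has }e\equiv0 .
\end{equation}

\begin{lemma}\label{lemma2.4}
A limit defined on all of ${\mathbb C}$, with $e\not\equiv0$, has $E>0$ and mass at least $2\pi$.
\end{lemma}

\begin{proof}
If $E\equiv0$ then $\Delta e^{2U}=-2e^{2U}B\le0$. A positive superharmonic function on ${\mathbb C}$ is constant, so $U$ is constant and $B=0$. Then $\phi$ is harmonic with finite Dirichlet integral, hence constant, and $e\equiv0$.

So we may assume that $E_+>0$, the case $E_->0$ being the same. Let the mass be $2\pi b$, and let a bar denote the mean over the circle $|z|=e^\tau$. Then $\bar\omega'\ge-b$. By the Cauchy-Schwarz inequality, $|\bar U|+|\bar\phi|\le C\sqrt\tau$ for $\tau\ge1$. Jensen's inequality now gives
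\[
\int_{\mathbb C}E_+\ge c\int_1^\infty\exp\left(2(1-b)\tau-C\sqrt\tau\right)d\tau
\]
with $c>0$. The left-hand side is finite, so $b\ge1$.
\end{proof}

\begin{lemma}\label{lemma2.5}
If $\limsup_j\int_D\mu_j<2\pi$ for a disc $D$, then $e_j$ is uniformly bounded on compact subsets of $D$.
\end{lemma}

\begin{proof}
Otherwise there is a smaller closed disc $D'$ on which the maximum of the function $\operatorname{dist}(z,\partial D')^2e_j(z)$ tends to infinity. Let it be attained at $z_j$, and use the coordinate $e_j(z_j)^{1/2}(z-z_j)$. Equations \eqref{eq2.2} keep their form. In the new coordinate $e_j(0)=1$, and $e_j\le4$ on discs that exhaust ${\mathbb C}$. The limit has $e(0)=1$ and mass less than $2\pi$, contradicting Lemma \ref{lemma2.4}.
\end{proof}

For the next lemma we use the coordinate $w$, and set
\[
\Xi=(\omega_\theta,U_\theta,\phi_\theta),\qquad F(\tau)=\int_0^{2\pi}|\Xi|^2d\theta .
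\]

\begin{lemma}\label{lemma2.6}
There is a universal $\epsilon_0>0$ such that if $e\le\epsilon_0^2$ on $[a,b]\times{\mathbb S}^1$, then $F''\ge F$ on $[a,b]$.
\end{lemma}

\begin{proof}
Differentiating \eqref{eq2.2} in $\theta$ gives a linear system for $\Xi$, with
\begin{equation}\label{eq2.8}
|\Delta\Xi|\le C\left(\sqrt e\,|\nabla\Xi|+e\,|\Xi|\right).
\end{equation}
Since $\Xi$ has zero mean on each circle, $F\le\int|\Xi_\theta|^2d\theta$. Hence for small $\epsilon_0$,
\[
F''=2\int\left(|\nabla\Xi|^2+\Xi\cdot\Delta\Xi\right)d\theta\ge\int|\nabla\Xi|^2d\theta\ge F.\qedhere
\]
\end{proof}

\subsection{Compactness}\label{subsection2.3}

Fix $q\ge2$ and write $\Sigma=\Sigma_{1,q}$. Fix a smooth metric $h_0$ on $\Sigma$ that is conformal to $|dw|^2$ and independent of $\theta$. The translations $\tau\mapsto\tau+t$ are smooth conformal maps of $\Sigma$ and take solutions to solutions. Call $h$ \emph{balanced} if $\int_\Sigma\chi\,dA_h=0$. Since $\chi$ increases from $-1$ to $1$, each metric has exactly one balanced translate.

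\begin{proposition}\label{proposition2.7}
Write $u^2h=e^{2\omega}h_0$. The set of balanced symmetric solutions $(\omega,U,\phi)$ of \eqref{eq1.5}--\eqref{eq1.7} on $\Sigma$, with $0\le\gamma\le\sqrt3$, is bounded in $C^{2,1/2}(\Sigma)$.
\end{proposition}

\begin{proof}
Take any sequence of such solutions. It suffices to find a bounded subsequence. In the first three steps $\omega$ and the densities refer to local coordinates, as in \eqref{eq2.1}.

\smallskip\noindent\emph{Step 1: a bound on the cylinder.} By \eqref{eq2.4}, the total mass is $2\pi(1+1/q)\le3\pi$. A disc of radius $1$ in the $w$-cylinder is disjoint from its image under $\theta\mapsto\theta+\pi$, and the two have equal mass. So each has mass at most $3\pi/2$. Applying Lemma \ref{lemma2.5} to arbitrary sequences of such discs, we see that $e_j$ is uniformly bounded in the coordinate $w$.

\smallskip\noindent\emph{Step 2: the two ends.} Choose $a_j<b_j$ so that $\{\tau<a_j\}$ has mass $\pi$ and $\{\tau>b_j\}$ has mass $\pi/q$. Use the uniformizing coordinates $e^{w-a_j}$ and $e^{-(w-b_j)/q}$. In each of these two planes the unit disc has mass $\pi$. So $e_j$ is locally uniformly bounded there, by Lemma \ref{lemma2.5} inside the unit disc and by Step 1 away from the origin.

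We obtain two limits on ${\mathbb C}$, each with mass $\pi$ in the unit disc. By Lemma \ref{lemma2.4}, both have $E>0$ and mass at least $2\pi$. The second plane covers the cylinder $q$ times, so on $\Sigma$ these limits account for masses of at least $2\pi$ and $2\pi/q$.

\smallskip\noindent\emph{Step 3: $b_j-a_j$ is bounded.} Suppose that $b_j-a_j\to\infty$, and work in the coordinate $w$. The two limits then use up all of the mass. So the mass of the neck
\[
Z_j=[a_j+L,\,b_j-L]\times{\mathbb S}^1
\]
is arbitrarily small if first $L$ and then $j$ are large, and the mass of $\{\tau<a_j+L\}$ is arbitrarily close to $2\pi$. By Step 1 and \eqref{eq2.7}, $e_j$ tends to zero along any sequence of points whose distances from both $\{\tau=a_j\}$ and $\{\tau=b_j\}$ tend to infinity. Also, the circle mean $\bar\omega$ obeys
\[
\bar\omega'(\tau)=1-\frac1{2\pi}\int_{\{\tau'<\tau\}}\mu .
\]
Let $\epsilon=\min(\epsilon_0,1/32)$. We can therefore fix $L$ so that $e_j\le\epsilon^2$ and $|\bar\omega_j'|\le\epsilon$ on $Z_j$ for all large $j$. From now on we drop the index $j$ from the fields. Constants will not depend on $j$.

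Let $d(\tau)$ be the distance to $\partial Z_j$. By Step 2, $\nabla\omega$, $\nabla U$, $\nabla\phi$, and $\log E$ are bounded where $d\le2$. Lemma \ref{lemma2.6} and the maximum principle give $F\le Ce^{-d}$. Interior estimates for the linear system \eqref{eq2.8} then give
\begin{equation}\label{eq2.9}
|\Xi|+|\nabla\Xi|\le Ce^{-d/2}\qquad\text{for }d\ge1 .
\end{equation}

We now restrict to the line $\theta=0$, where $\phi=\phi_\tau=U_\theta=\omega_\theta=0$ by symmetry. Define
\[
W(\tau)=\log E(\tau,0)=(2\omega-6U)(\tau,0).
\]
By \eqref{eq2.9}, $|\omega_\tau-\bar\omega'|\le Ce^{-d/2}$. Hence $|W'|\le8\epsilon+Ce^{-d/2}$, and so
\begin{equation}\label{eq2.10}
E(\tau,0)\ge c\,e^{-d/4}
\end{equation}
with $c>0$. On the other hand, $W\to-\infty$ at the middle of the neck. So $W$ attains its minimum over the neck at an interior point $\tau_j$, and $d(\tau_j)\to\infty$ by \eqref{eq2.10}.

At $(\tau_j,0)$, the quantities $\phi_\theta$, $U_{\theta\theta}$, and $\omega_{\theta\theta}$ are $o(E)$, by \eqref{eq2.9} and \eqref{eq2.10}. Since $W'=0$ there, $\omega_\tau=3U_\tau$. The first equation of \eqref{eq2.2} and the real part of \eqref{eq2.3} give
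\[
\omega_{\tau\tau}=-U_\tau^2-E+o(E),\qquad U_{\tau\tau}=2\omega_\tau U_\tau-3U_\tau^2+o(E)=3U_\tau^2+o(E).
\]
Therefore
\[
W''(\tau_j)=-20\,U_\tau^2-2E+o(E)<0
\]
for large $j$. This is impossible at a minimum.

\smallskip\noindent\emph{Step 4: conclusion.} Translate the solutions so that $a_j=0$. By Steps 2 and 3, the densities $e_j$ are uniformly bounded relative to $h_0$. Write $u^2h=e^{2\omega}h_0$. Then $\omega$, $U$, and $\phi$ have bounded $h_0$-Laplacians, so they are bounded in $C^{1,1/2}$ up to additive constants.

It remains to bound these constants. The function $\phi$ vanishes at $\theta=0$, so it is bounded. Integrating \eqref{eq1.6} shows that $u^2=\cosh2\gamma\phi$ somewhere, so $U$ is bounded. The limits in Step 2 have $0<E<\infty$, so $\omega$ is bounded. Schauder estimates now give a bound in $C^{2,1/2}$.

In particular the translated area forms are uniformly comparable with $dA_{h_0}$. So the translations that restore the balancing condition are bounded, and the original sequence is bounded too.
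\end{proof}

\subsection{The proofs}\label{subsection2.4}

We prove Proposition \ref{proposition1.5} first, since Theorem \ref{theorem1.1} follows from it.

\begin{proof}[Proof of Proposition \ref{proposition1.5}]
Write $u^2h=e^{2\omega}h_0$, and interpret derivatives and the densities \eqref{eq2.1} using $h_0$. The first equation of \eqref{eq2.2} becomes $\Delta\omega=\frac12R_{h_0}-\mu$, and the others are unchanged. Let ${\mathcal B}$ be the Banach space of quadruples $(\omega,U,\kappa,\phi)$, where $\kappa\in{\mathbb R}$ and the three functions lie in $C^{1,1/2}(\Sigma)$ and have the parities of a symmetric solution.

The operator $L_U=-\Delta-2\nabla U\cdot\nabla$ is symmetric with respect to $e^{2U}dA_{h_0}$, and its kernel consists of the constants. It is therefore invertible on functions with the parities of $\phi$. Define $T_\gamma:{\mathcal B}\to{\mathcal B}$ by
\[
T_\gamma\begin{pmatrix}\omega\\U\\\kappa\\\phi\end{pmatrix}=
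\begin{pmatrix}
(1-\Delta)^{-1}\left(\omega+\mu-\frac12R_{h_0}\right)\\
(1-\Delta)^{-1}\left(U+2|\nabla U|^2-E+(1+\kappa\chi)B\right)\\
\kappa-\int_\Sigma\chi\,dA_h\\
\gamma L_U^{-1}(E_+-E_-)
\end{pmatrix}.
\]
By Schauder theory, this is a continuous family of compact $C^1$ maps. Its fixed points are smooth. By Lemma \ref{lemma2.2} they have $\kappa=0$, so they are exactly the balanced symmetric solutions of \eqref{eq1.5}--\eqref{eq1.7}. By Proposition \ref{proposition2.7}, the Leray-Schauder degree of $I-T_\gamma$ on a large ball is defined and independent of $\gamma\in[0,\sqrt3]$.

By Lemma \ref{lemmaA.1} there is exactly one fixed point $x_*$ with $\phi=0$, and it does not depend on $\gamma$. The derivative $I-DT_\gamma(x_*)$ is block diagonal. The block acting on $(\omega,U,\kappa)$ is independent of $\gamma$, and is invertible by Lemma \ref{lemmaA.1}. The block acting on $\phi$ is $I-2\gamma^2L_U^{-1}E$. The operator $L_U^{-1}E$ is self-adjoint with respect to $u^{-2}dA_h$, and its eigenvalues are the reciprocals of the numbers $\Lambda_i$ of Lemma \ref{lemmaA.2}.

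If $I-DT$ is invertible at a fixed point, the index of that point is $(-1)^n$, where $n$ is the total algebraic multiplicity of the real eigenvalues of $DT$ greater than $1$ \cite[Chapter 2]{Deimling}. Let $\iota=\pm1$ be the index of $x_*$ at $\gamma=0$. Since $T_0$ has no other fixed point, the degree is $\iota$. At $\gamma=\sqrt3$ we have $\Lambda_1<2\gamma^2<\Lambda_2$ by Lemma \ref{lemmaA.2}, so the index of $x_*$ is $-\iota$. Hence $T_{\sqrt3}$ has another fixed point, and it must have $\phi\not\equiv0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem1.1}]
Lift the solution of Proposition \ref{proposition1.5} to ${\mathbb S}^3$ by Lemma \ref{lemma2.3}, and let $Z$ be a Killing field of $g$. By Lemma \ref{lemma2.1}, $Z$ preserves $K$ and $\Gamma$. So it descends to a Killing field $\bar Z$ of $(\Sigma,h)$ that preserves $\phi$.

The flow of $\bar Z$ is conformal and fixes the only cone point. So in the coordinate $z=e^w$, $\bar Z$ is the real part of $(az+b)\partial_z$ for constants $a,b$. The map $z\mapsto-z$ is an isometry of $h$, so the real parts of $az\partial_z$ and $b\partial_z$ are separately Killing. Translations and dilations of the plane cannot preserve an area form of finite total area. Hence $b=0$ and $a$ is imaginary, so $\bar Z$ is a constant multiple of $\partial_\theta$.

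If $\bar Z\ne0$, then $\phi$ is independent of $\theta$. Being odd in $\theta$, it would vanish, which it does not. Thus $Z=cK$ for some function $c$, and Killing's equation forces $c$ to be constant.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary1.3}]
If $n$ is prime to $q$, the subgroup ${\mathbb Z}_n$ of the circle acts freely on ${\mathbb S}^3$ and preserves $(g,X)$. The quotient is a lens space, and its Killing fields lift to ${\mathbb S}^3$. For the second statement take the product with a flat torus. The product solves \eqref{eq1.2}, and the Killing algebra of a product of closed manifolds is the sum of those of the factors.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem1.4}]
Both statements are invariant under homothety, so we may use Lemma \ref{lemma2.3}. A Killing field of $h$ that preserves $u$ and $\phi$ also preserves $d\eta$. It therefore lifts to a Killing field of $g$, both locally and, since $H^1(\Sigma_{p,q};{\mathbb R})=0$, globally. By Lemma \ref{lemma2.1}, any Killing field of $g$ independent of $K$ makes the solution toric.

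To prove (ii), take a sequence of solutions with $p,q\to\infty$. The total mass tends to zero by \eqref{eq2.4}. By Lemma \ref{lemma2.5} and \eqref{eq2.7}, applied to arbitrary discs of radius $1$ in the cylinder, $\sup e_j\to0$ in the coordinate $w$. So for large $j$, Lemma \ref{lemma2.6} gives $F''\ge F$ on the whole line. But $F\to0$ as $\tau\to\pm\infty$. Hence $F=0$, the solution is independent of $\theta$, and it is toric.

To prove (i), let $A$ be the area of $(\Sigma_{p,q},h)$, and let $n_x$ be the order of the isotropy group at $x$. If $P$ is the period of $\xi$, then $\vol({\mathbb S}^3,g)=PA$ and $\Gamma\ell=Pu^2/n_x$. So \eqref{eq1.4} says that
\begin{equation}\label{eq2.11}
A\le4\pi u(x)^2/n_x .
\end{equation}
We use the method of Bavard and Pansu \cite{BP}. Let $I(a)$ be the infimum of $\int_{\partial\Omega}u\,ds$ over regions $\Omega$ of area $a$. The function $I$ is continuous on $[0,A]$ and vanishes at the endpoints.

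For $0<a<A$ there is a minimizer $\Omega_a$, whose boundary is smooth away from the cone points \cite{Morgan}. Along it, $H:=uk+u_n$ is constant, where $n$ is the outward normal and $k$ is the geodesic curvature. The boundary does not meet a cone point. If it did, two of its arcs would meet there at an angle of at most $\pi/2$. Cutting off this corner would save length to first order and change the area only to second order.

Move $\partial\Omega_a$ a distance $r$ along $n$, and let $L(r)$ and $a(r)$ be the resulting weighted length and area. At $r=0$ we have $a'=\int ds$, $L'=Ha'$, and
\[
a''=\int k\,ds,\qquad L''=\int\left(\hess u(n,n)+2ku_n-\tfrac12uR_h\right)ds .
\]
Let $T$ be the unit tangent, so that $\hess u(T,T)=u_{ss}+ku_n$. By \eqref{eq2.3},
\[
\Delta u=2\hess u(T,T)+u(\phi_s^2-\phi_n^2).
\]
Eliminating $R_h$ by \eqref{eq1.5} and then $\cosh2\gamma\phi$ by \eqref{eq1.6}, we find
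\[
\hess u(n,n)-\tfrac12uR_h=-3\hess u(T,T)-2u\phi_s^2-u^{-1}\left(1+|\nabla u|^2\right).
\]
Since $k(u_n+H)=u^{-1}(H^2-u_n^2)$, it follows that
\begin{equation}\label{eq2.12}
L''-Ha''=-\int\left(u^{-1}\left(1+H^2+u_s^2\right)+2u\phi_s^2\right)ds .
\end{equation}
Now $(a')^2\le L\int u^{-1}ds$. So, regarding $L$ as a function of $a$, we get $L\,d^2L/da^2\le-(1+H^2)$. That is,
\begin{equation}\label{eq2.13}
\frac{d^2}{da^2}L^2\le-2,
\end{equation}
with equality if and only if $u_s=\phi_s=0$ along $\partial\Omega_a$.

The function $L^2$ touches $I^2$ from above at $a$. Hence $G(a):=I(a)^2-a(A-a)$ is concave. It vanishes at the endpoints, so $G\ge0$. Small discs about $x$ show that $I(a)^2\le\left(4\pi u(x)^2/n_x+o(1)\right)a$ as $a\to0$. This proves \eqref{eq2.11}.

Suppose that equality holds at some $x$. Then $G$ has zero slope at $a=0$, so $G\equiv0$ and equality holds in \eqref{eq2.13} for every $a$. Thus $u_s=\phi_s=0$ on each $\partial\Omega_a$. The $(n,T)$ component of \eqref{eq2.3} shows that $|\nabla u|$ is also locally constant there. So the $2$-forms $du\wedge d\phi$ and $du\wedge d|\nabla u|^2$ vanish along every $\partial\Omega_a$.

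Solutions of the elliptic system \eqref{eq2.2} are real-analytic. The zero set of a nonzero analytic $2$-form is a finite graph, and can contain the boundaries of only finitely many regions. Hence both forms vanish identically. Near a point where $du\ne0$, it follows that $\phi$ and $|\nabla u|$ are functions of $u$, and by \eqref{eq1.6} so is $\Delta u$. There $h=N(u)^2du^2+S(u)^2dy^2$ in suitable coordinates, and $\partial_y$ is a local Killing field preserving $u$ and $\phi$. If instead $u$ is constant, then $\phi$ is constant by \eqref{eq2.3} and $R_h$ is constant by \eqref{eq1.5}, so again there is such a field. Its lift is a local Killing field of the analytic metric $g$. It extends to the simply connected manifold ${\mathbb S}^3$ by Nomizu's theorem \cite{Nomizu}, and the solution is toric.

Conversely, suppose that the solution is toric. By Lemma \ref{lemma2.1} the torus commutes with $K$, so it induces a rotation of $\Sigma_{p,q}$ preserving $h$, $u$, and $\phi$. The orbits of this rotation are parallel curves on which $u$, $\phi$, and $H$ are constant. For this family of curves \eqref{eq2.13} is an equality, so $L^2=a(A-a)$. Letting $a\to0$ gives equality in \eqref{eq2.11} at a fixed point of the rotation.
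\end{proof}

\appendix
\section{The explicit solution with $\phi=0$}\label{appendix}

\noindent We work on $\Sigma=\Sigma_{1,q}$ with $q\ge2$, and write $h=e^{2\sigma}|dw|^2$. Let $\zeta=e^{-w/q}$. When $\phi=0$ the equations do not involve $\gamma$.

\begin{lemma}\label{lemmaA.1}
There is exactly one balanced symmetric solution with $\phi=0$. At this solution, the linearization in $(\omega,U,\kappa)$ of \eqref{eq2.2} and the balancing condition has no nonzero symmetric solution.
\end{lemma}

\begin{proof}
When $\phi=0$, equation \eqref{eq2.3} says that $e^{-2\sigma}u_{\bar w}$ is holomorphic. Up to a factor, this function is the $\partial_w$ component of $\nabla u$. The field $\nabla u$ vanishes at $e^w=0$ by symmetry, and at $\zeta=0$ by invariance under the isotropy group. So the function is bounded, hence constant. It is real at $\theta=0$. Therefore
\begin{equation}\label{eqA.1}
u_\theta=0,\qquad u_\tau=c\,e^{2\sigma}
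\end{equation}
for a real constant $c$. If $c=0$ then $h$ has constant curvature, which is impossible on $\Sigma_{1,q}$. So $c\ne0$, and \eqref{eq1.6} integrates to
\begin{equation}\label{eqA.2}
c\,u\,u_\tau=2\nu-u-u^{-1}
\end{equation}
for a constant $\nu$. Differentiating and using \eqref{eqA.1}, we get
\begin{equation}\label{eqA.3}
\sigma_\tau=\frac{1-\nu u}{c\,u^3}.
\end{equation}

Let $u_-\ne u_+$ be the limits of $u$ as $\tau\to-\infty$ and $\tau\to+\infty$. Smoothness on $\Sigma$ requires $u_\tau\to0$ at both ends, and $\sigma_\tau\to1$ and $\sigma_\tau\to-1/q$ respectively. Thus
\begin{equation}\label{eqA.4}
u_\pm+u_\pm^{-1}=2\nu,\qquad1-\nu u_-=c\,u_-^3,\qquad1-\nu u_+=-c\,u_+^3/q .
\end{equation}
The first pair of equations gives $u_+u_-=1$. The ratio of the other two then gives $u_+^4=q$. Hence
\begin{equation}\label{eqA.5}
u_\pm=q^{\pm1/4},\qquad2\nu=u_++u_-,\qquad c=\frac{u_+-u_-}{2u_-^2}.
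\end{equation}
Equation \eqref{eqA.2} now determines $u$ up to translation, and the balancing condition fixes the translation.

Conversely, define $u$ and $\sigma$ by \eqref{eqA.1}, \eqref{eqA.2}, and \eqref{eqA.5}. The equilibria $u_\pm$ of \eqref{eqA.2} are simple, with exponents $2$ and $-2/q$. So near the two ends $u$ is an analytic function of $|e^w|^2$ and of $|\zeta|^2$ respectively, with nonzero derivative at the origin. Hence $u$ and $h$ are smooth on $\Sigma$. Equation \eqref{eq1.6} holds by construction. Equation \eqref{eq1.5} reads $-\sigma_{\tau\tau}=u_{\tau\tau}/u+e^{2\sigma}u^{-4}$, and by \eqref{eqA.3} both sides equal $e^{2\sigma}(3-2\nu u)u^{-4}$.

Now take a symmetric solution of the linearized problem, and denote variations by a dot. We linearize each step above. The linearization of \eqref{eq2.5} gives $\dot\kappa=0$ and $\dot Q=0$. So the variation of $e^{-2\sigma}u_{\bar w}$ is holomorphic and bounded, and is real at $\theta=0$. Hence $\dot u$ and $\dot\sigma$ are independent of $\theta$, and the linearizations of \eqref{eqA.1}--\eqref{eqA.3} hold for some constants $\dot c$ and $\dot\nu$.

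Since $\dot u$ and $\dot\sigma$ are smooth on $\Sigma$, both $\dot u_\tau$ and $\dot\sigma_\tau$ tend to zero at the ends. So the linearization of \eqref{eqA.4} holds. As $u_\pm\ne1$, the same elimination as before gives $\dot u_\pm=\dot\nu=\dot c=0$. Then $\dot u$ solves the variational equation of the autonomous equation \eqref{eqA.2}. So $\dot u=tu_\tau$ for a constant $t$, and $\dot\sigma=t\sigma_\tau$. The linearized balancing condition becomes $t\int\chi_\tau\,dA_h=0$, so $t=0$.
\end{proof}

\begin{lemma}\label{lemmaA.2}
For the solution of Lemma \ref{lemmaA.1}, let $0<\Lambda_1\le\Lambda_2\le\cdots$ be the eigenvalues of
\[
-\dv(u^2\nabla\psi)=\Lambda u^{-2}\psi
\]
on functions that change sign under $\theta\mapsto-\theta$ and under $\theta\mapsto\theta+\pi$. Then $\Lambda_2>6$. If $2\le q\le9$, then $\Lambda_1<6$.
\end{lemma}

\begin{proof}
Define a coordinate $s\in(0,1)$ by $u_-/u=1-\delta s$, where $\delta=1-q^{-1/2}$. Put $\rho=(u/u_-)^2=(1-\delta s)^{-2}$, so that $1<\rho<q$. By \eqref{eqA.1}, \eqref{eqA.2}, and \eqref{eqA.5},
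\[
s_\tau=2s(1-s)/\rho,\qquad e^{2\sigma}=4u_-^4s(1-s).
\]
The Rayleigh quotient is therefore
\begin{equation}\label{eqA.6}
\iint\left(s(1-s)\psi_s^2+\frac{\rho^2\psi_\theta^2}{4s(1-s)}\right)ds\,d\theta\ \Big/\iint\psi^2\,ds\,d\theta .
\end{equation}
If $\rho$ is replaced by $1$, this is the Rayleigh quotient of the unit round sphere, and the form domain is unchanged. The admissible spherical harmonics are those proportional to $\sin n\theta$ with $n$ odd. Their two lowest eigenvalues are $2$ and $6$, and both are simple. Since $\rho>1$, and $\psi_\theta\not\equiv0$ for every admissible $\psi\ne0$, the min-max principle gives $\Lambda_2>6$.

Now take $\psi=s^{1/2}(1-s)^{3/2}\sin\theta$. Apart from a common factor of $\pi$, the denominator of \eqref{eqA.6} is $\int_0^1s(1-s)^3ds=\frac1{20}$, and the two terms of the numerator are
\[
\frac14\int_0^1(1-s)^2(1-4s)^2ds=\frac1{20},\qquad\frac14\int_0^1\frac{(1-s)^2}{(1-\delta s)^4}\,ds=\frac1{12(1-\delta)}=\frac{\sqrt q}{12}.
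\]
Hence $\Lambda_1\le1+\frac53\sqrt q$, which is less than $6$ for $q\le8$. For $q=9$ the bound equals $6$. But then $\psi$ behaves like $|\zeta|^3\sin(9\arg\zeta)$ at the cone point. It is not smooth there, so it is not an eigenfunction, and again $\Lambda_1<6$.
\end{proof}

\end{document}
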